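# The Heine–Shephard problem: semialgebraicity and undecidability for mixed volumes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Heine–Shephard problem asks for a complete system of inequalities between the mixed volumes of $n$ convex bodies in $\mathbb R^d$. We prove that a finite description by polynomial inequalities exists if and only if $n\le2$ or $d\le2$. For every $d\ge3$ and every sufficiently large fixed $n$, no algorithm recognizes volume polynomials, and no algorithm decides whether a polynomial inequality between mixed volumes is valid. We also prove the conjecture of Averkov, Borger and Soprunov on the largest volume of a Minkowski sum with given mixed volume.

## 1. Introduction

A *convex body* is a nonempty compact convex set. For convex bodies $K_1,\dots,K_n\subset\mathbb R^d$, the *volume polynomial*
$$f_K(x)=\operatorname{vol}(x_1K_1+\dots+x_nK_n),\qquad x\in\mathbb R^n_{\ge0},$$
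is homogeneous of degree $d$. Up to multinomial factors, its coefficients are the mixed volumes $V(K_{i_1},\dots,K_{i_d})$. Let $\mathcal V(n,d)$ be the set of all these polynomials, identified with their vectors of mixed volumes. Describing this set is called the Heine–Shephard problem, or Alexandrov's problem [GS, Hu].

### Previous results

Heine [He] described $\mathcal V(3,2)$, and Shephard [Sh] described $\mathcal V(2,d)$. These have remained the only solved cases with $n,d\ge2$; see [GS]. Known necessary conditions include the Lorentzian property [BH], the Plücker-type inequalities [AS], and the correlation inequalities of Huh, Michałek, Wang and Xiao [HMWX].

Averkov, Borger and Soprunov [ABS, Problem 6.3] asked whether $\mathcal V(n,d)$ is *semialgebraic*, that is, defined by a finite Boolean combination of polynomial inequalities. Averkov and Soprunov [AS] proved that the projection of $\mathcal V(n,2)$ which forgets the areas has semialgebraic closure. They left the semialgebraicity of $\mathcal V(n,2)$ open. On the algorithmic side, Chan and Pak [CP] proved hardness results for recognizing equality in the Alexandrov–Fenchel inequality for given polytopes, which is a decidable problem.

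### New results

We answer the semialgebraicity question for all $n$ and $d$.

**Theorem A.** *The set $\mathcal V(n,d)$ is semialgebraic if and only if $n\le2$ or $d\le2$. Every element of $\mathcal V(n,2)$ is realized by polygons with at most $(n+1)(n+2)$ vertices each, and a semialgebraic description of $\mathcal V(n,2)$ over $\mathbb Q$ can be computed from $n$.*

The obstruction for three bodies in $\mathbb R^3$ is explicit. Put
$$g_{\varepsilon,m}=x_1^2(x_2+4x_3)+(1-\varepsilon)x_2^2\big(x_1+\tfrac14x_3\big)+(1-\varepsilon)x_3^2(x_1+x_2)+m\,x_1x_2x_3. \tag{1}$$
As $\varepsilon\downarrow0$, the infimum of the $m$ for which this is a volume polynomial is $\frac{17}4-\Theta(\varepsilon^2\log\frac1\varepsilon)$.

With more bodies, even an algorithmic description is impossible.

**Theorem B.** *There is an absolute constant $n_0$ such that, for every fixed $d\ge3$ and $n\ge n_0$, it is undecidable whether a polynomial with integer coefficients belongs to $\mathcal V(n,d)$.*

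**Theorem C.** *Fix $d\ge3$ and $n\ge33$. It is undecidable whether a homogeneous polynomial inequality with integer coefficients holds between the mixed volumes of all $n$-tuples of convex bodies in $\mathbb R^d$.*

For $d=2$ both problems are decidable, by Theorem A and Tarski's theorem. In every dimension, false inequalities can be enumerated by testing rational polytopes. Theorem C therefore shows that no sound, effectively axiomatized theory proves all true inequalities between mixed volumes in $\mathbb R^3$. We have not optimized the number of bodies in Theorems B and C.

Finally, we prove [ABS, Conjecture 1.5]. That paper proves it for $\ell=1$ and for $d\le3$, and gives the bound $O(m^d)$ in general.

**Theorem D.** *Let $K_1,\dots,K_d\subset\mathbb R^d$ be convex bodies of volume at least $1$, and let $m=V(K_1,\dots,K_d)$. For $1\le\ell\le d$,*
$$\operatorname{vol}(K_1+\dots+K_\ell)\le(m+\ell-1)^d .$$
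*Equality holds exactly when, up to translations, one of $K_1,\dots,K_\ell$ is $mK$ and the other $d-1$ bodies are $K$, where $\operatorname{vol}K=1$.*

## 2. Conventions

We write $\mathbb N=\{0,1,2,\dots\}$ and
$$[K_1,\dots,K_d]=d!\,V(K_1,\dots,K_d).$$
For segments, this is the absolute determinant of their direction vectors. The notation $K[j]$ means $j$ copies of $K$. Polygons may be segments or points.

We use the standard properties of mixed volumes [Sc, Chapter 5]: multilinearity, monotonicity, the facet and projection formulas, and Lipschitz continuity on bounded families. We also use two standard facts.

* **Degrees.** If $f_K\ne0$, its total degree in the variables $x_i$, $i\in I$, is $\dim\sum_{i\in I}K_i$.
* **Normalization.** If $L=\sum K_i$ has positive volume, John's theorem gives a volume-preserving linear map after which $L$ lies between balls of radii $r$ and $dr$. Here $r$ is comparable to $(\operatorname{vol}L)^{1/d}$.

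Normalization and Blaschke selection show that $\mathcal V(n,d)$ is closed, as in [Sh]. By Shephard's theorem, $\mathcal V(2,d)$ is the closure of the set of positive log-concave sequences of mixed volumes, so it is semialgebraic. The cases $n=1$ and $d=1$ of Theorem A are trivial. For facts about semialgebraic sets we refer to [BCR].

## 3. The plane

Write a planar convex body as
$$A=\{(x,y):x_0\le x\le x_1,\ f^-(x)\le y\le f^+(x)\}.$$
Let $w(A)=x_1-x_0$, and let $\ell(A)$ be the average length of the fibres over $x_0$ and $x_1$. The *slope measures* $\mu_A^\pm$ are the images of Lebesgue measure on $[x_0,x_1]$ under $(f^\pm)'$. They have mass $w(A)$ and finite first moment. All these quantities are linear in the surface area measure of $A$, so they are Minkowski linear. We extend them, and the bracket, to formal real linear combinations of bodies.

**Lemma 3.1.** *For planar convex bodies $A,B$,*
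$$[A,B]=\frac12\sum_\pm\iint|s-t|\,d\mu_A^\pm(s)\,d\mu_B^\pm(t)+\ell(A)w(B)+\ell(B)w(A). \tag{2}$$
*If $D$ is a formal combination with $w(D)=0$, then*
$$-[D,D]=\sum_\pm\int_{\mathbb R}\mu_D^\pm((-\infty,t])^2\,dt. \tag{3}$$

*Proof.* Take $x_0=0$ and $x_1=w$, and put $g=(f^+)'$. Since $g$ is nonincreasing, the area between the graph of $f^+$ and its chord is
$$\int_0^w(w/2-x)g(x)\,dx=\frac14\int_0^w\!\!\int_0^w|g(x)-g(x')|\,dx\,dx'.$$
The lower cap is treated in the same way. The trapezoid between the two chords has area $\ell(A)w(A)$. This proves (2) for $A=B$, and polarization gives the general case.

For (3), substitute $|s-s'|=\int(\mathbf 1_{s\le t}-\mathbf 1_{s'\le t})^2dt$ in (2), and use that $\mu_D^\pm$ has total mass zero. ∎

**Proof of Theorem A for $d=2$.** Put $N=\binom{n+2}2$. First let $K_1,\dots,K_n$ be polygons, rotated so that no edge is vertical. There are slopes $s_1<\dots<s_M$ and numbers $a_{ik}^\pm\ge0$ such that $\mu_{K_i}^\pm=\sum_ka_{ik}^\pm\delta_{s_k}$. The upper and lower chains of $K_i$ have common endpoints, which means
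$$\sum_k(a_{ik}^+-a_{ik}^-)=0,\qquad \sum_ks_k(a_{ik}^+-a_{ik}^-)=0. \tag{4}$$
Conversely, any $s_1\le\dots\le s_M$ and $a_{ik}^\pm\ge0$ satisfying (4) define polygons with these slope measures and with $\ell=0$.

Keep the $a_{ik}^\pm$ fixed and vary the gaps $s_{k+1}-s_k\ge0$. By the first equation in (4), the second is a linear equation in the gaps. By (2), each $[K_i,K_j]$ is also a linear form in the gaps. Thus closing up the polygons and preserving all mixed areas imposes $n+\binom{n+1}2=N-1$ linear equations.

By Carathéodory's theorem for cones, these equations have a nonnegative solution with at most $N-1$ nonzero gaps. The resulting polygons use at most $N$ slopes, so each has at most $2N$ vertices.

Now let $0\ne f\in\mathcal V(n,2)$ be arbitrary. It is a limit of volume polynomials of polygons, which we may take to have at most $2N$ vertices. After normalization and translations, these polygons are uniformly bounded. Along a subsequence their vertices converge, and the limiting polygons realize $f$. The zero polynomial is realized by points.

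The area of the convex hull of a fixed number of points is a semialgebraic function of the points, given by an explicit formula over $\mathbb Q$. Hence $\mathcal V(n,2)$ is the image of $\mathbb R^{4Nn}$ under an explicit semialgebraic map. Quantifier elimination finishes the proof. ∎

## 4. Three bodies in dimension at least three

For $n\ge3$, the set $\mathcal V(3,d)$ is a coordinate projection of $\mathcal V(n,d)$. It remains to prove that $\mathcal V(3,d)$ is not semialgebraic when $d\ge3$. In this section, $c$ and $C$ denote positive absolute constants.

### 4.1. Cutting corners from three rectangles

Consider the rectangles of area one
$$Q_1=\{0\}\times[0,1]^2,\qquad Q_2=[0,1]\times\{0\}\times[0,1],\qquad Q_3=[0,4]\times[0,\tfrac14]\times\{0\}.$$
Call $(K_1,K_2,K_3)$ *inscribed* if each $K_i\subset Q_i$ has positive area and meets all four sides of $Q_i$. Put
$$A_i=1-\operatorname{area}K_i,\qquad T=\tfrac{17}4-[K_1,K_2,K_3].$$
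The coefficient of $x_i^2x_j$ in $f_K$ is the area of $K_i$ times the width of $K_j$ normal to $K_i$. Thus
$$\begin{aligned}f_K={}&(1-A_1)x_1^2(x_2+4x_3)+(1-A_2)x_2^2(x_1+\tfrac14x_3)\\&+(1-A_3)x_3^2(x_1+x_2)+(\tfrac{17}4-T)x_1x_2x_3.\end{aligned} \tag{5}$$

Suppose the $K_i$ are polygons, and read indices modulo $3$. For an edge $E$ of $K_i$ not parallel to a coordinate axis, let $a_E$ and $b_E$ be the lengths of its projections to the axes $i+1$ and $i+2$.

For $\sigma\in\{+,-\}^3$, let $\Gamma_i^\sigma$ be the chain of these edges whose outer normals have signs $(\sigma_{i+1},\sigma_{i+2})$. This chain may be empty, and it does not depend on $\sigma_i$. It cuts off a corner of $Q_i$, whose area we call $A_i^\sigma$. The four corner areas add up to $A_i$. Define a measure on $\mathbb R$ by
$$\nu_i^\sigma=\sum_{E\in\Gamma_i^\sigma}\sqrt{a_Eb_E}\;\delta_{\frac12\log(a_E/b_E)}.$$

**Lemma 4.1.** *For inscribed polygons,*
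$$2A_i^\sigma=\iint e^{-|s-t|}\,d\nu_i^\sigma(s)\,d\nu_i^\sigma(t),\qquad T=\sum_\sigma\iiint e^{-|t_1+t_2+t_3|}\,d\nu_1^\sigma\,d\nu_2^\sigma\,d\nu_3^\sigma. \tag{6}$$

*Proof.* The edges of a chain occur in the order of the ratios $b_E/a_E$. Optimizing over its vertices shows that the support functions satisfy
$$(h_{Q_i}-h_{K_i})(u)=\sum_{E\in\Gamma_i^\sigma}\min(a_E|u_{i+1}|,\ b_E|u_{i+2}|) \tag{7}$$
for $u$ in the closed octant $\sigma$. Triangulating the removed corner from the vertex of $Q_i$ then gives
$$2A_i^\sigma=\sum_{E,F\in\Gamma_i^\sigma}\min(a_Eb_F,\ b_Ea_F).$$
This is the first formula.

The projection formula gives $[K_1,K_2,Q_3]=4+\frac14$. By the facet formula,
$$T=\sum_{|u|=1}(h_{Q_3}-h_{K_3})(u)\,[K_1^u,K_2^u],$$
where $K^u$ is the face with outer normal $u$. The first factor vanishes if $u_1u_2=0$. If $u_1u_2\neq0$ and $u_3=0$, each face is a point or is parallel to the third axis, so the second factor vanishes.

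The nonzero terms in the open octant $\sigma$ come from pairs $E\in\Gamma_1^\sigma$, $F\in\Gamma_2^\sigma$. Each pair determines one $u$. The vector $[E,F]\,u$ is, up to sign, the cross product of the two edges, and its absolute coordinates are $(a_Ea_F,\ b_Eb_F,\ a_Eb_F)$. By (7), the pair contributes
$$\sum_{G\in\Gamma_3^\sigma}\min(a_Ea_Fa_G,\ b_Eb_Fb_G).$$
This gives the second formula. ∎

**Lemma 4.2.** *Every inscribed triple satisfies $T\le4\sqrt{A_1A_2}$. If $A_3<\eta\le\frac12$, then also*
$$T\le C\sqrt{A_1A_2\,\eta\log(1/\eta)}.$$

*Proof.* By approximation, assume that the bodies are polygons. The kernel $e^{-|s-t|}$ is positive definite and invariant under translations and reflection. For fixed $t_3$, Cauchy–Schwarz therefore bounds the integral over $t_1,t_2$ in (6) by $2\sqrt{A_1^\sigma A_2^\sigma}$. Summing first over $\sigma_3$, and using Cauchy–Schwarz again, gives
$$T\le2\Lambda\sqrt{A_1A_2},\qquad \Lambda=\sum_E\sqrt{a_Eb_E},$$
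where $E$ ranges over the four chains of $K_3$. Since $\sum a_E\le8$ and $\sum b_E\le\frac12$, we have $\Lambda\le2$.

For the second bound, let $\nu$ be one of the measures $\nu_3^\sigma$. Then $\int e^{|t|}d\nu\le4+\frac14$. Also, (6) gives $\sum_{j\in\mathbb Z}\nu([j,j+1))^2\le2e\eta$. For any integer $L\ge1$, splitting $\mathbb R$ into $[-L,L)$ and its complement yields
$$\nu(\mathbb R)\le\sqrt{4eL\eta}+5e^{-L}.$$
Taking $L=\lceil\log(1/\eta)\rceil$ gives $\Lambda\le C\sqrt{\eta\log(1/\eta)}$. ∎

### 4.2. The logarithm

**Proposition 4.3.** *For all sufficiently small $\varepsilon>0$, the polynomials (1) have the following properties.*

1. *There is $m\le\frac{17}4-c\,\varepsilon^2\log\frac1\varepsilon$ with $g_{\varepsilon,m}\in\mathcal V(3,3)$.*
2. *If $g_{\varepsilon,m}+\theta x_3^2(x_1+x_2)\in\mathcal V(3,3)$ for some $\theta\ge0$, then $m\ge\frac{17}4-C\varepsilon^2\log\frac1\varepsilon$.*

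*Proof.* (1) Put $L=\lfloor\frac14\log\frac1\varepsilon\rfloor$ and $\kappa=\frac1{68}$, and set
$$A_1=\kappa^2\varepsilon^2L,\qquad A_2=A_3=\varepsilon+(1-\varepsilon)A_1.$$
Let $b_L=\frac12\sum_{|j|,|k|\le L}e^{-|j-k|}$, so that $L\le b_L\le4L$. Put $r_i=\sqrt{A_i/b_L}$.

Cut the $(+,+)$ corner from $Q_i$ along the convex chain whose edges have $(a_E,b_E)=(r_ie^j,r_ie^{-j})$ for $|j|\le L$. The chain fits, because its total extent in each direction is at most $2r_ie^L=O(\varepsilon^{1/4})$. By (6), the area removed is $A_i$. Keeping only triples of indices with sum zero in (6) gives
$$T\ge L^2r_1r_2r_3\ge\tfrac18\kappa\varepsilon^2L.$$
By (5), the volume polynomial is $(1-A_1)g_{\varepsilon,m}$, where
$$(1-A_1)\big(\tfrac{17}4-m\big)=T-\tfrac{17}4A_1. \tag{8}$$
The right side is at least $\kappa\varepsilon^2L/16$. Rescaling the bodies proves (1).

(2) Let $K_1,K_2,K_3$ realize the polynomial. By the degree rule, each is two-dimensional. After translation, $K_i$ spans the kernel of a linear form $\lambda_i$. The coefficient $c_{ij}$ of $x_i^2x_j$ equals $\rho_iw_{ij}$, where $\rho_i>0$ and $w_{ij}$ is the length of $\lambda_i(K_j)$. These coefficients are positive for $i\ne j$, so no two of the forms are proportional.

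Suppose the three forms were dependent. We could scale them so that $\lambda_1+\lambda_2+\lambda_3=0$. Then $w_{ij}=w_{kj}$ for distinct $i,j,k$, and hence $c_{12}c_{23}c_{31}=c_{13}c_{21}c_{32}$. In our polynomial these products differ by a factor of $16$. So the forms are independent.

Use them as coordinates, scaled so that $w_{12}=w_{21}=w_{31}=1$. The ratios $c_{ij}/c_{ik}$ then give $w_{13}=4$, $w_{23}=\frac14$ and $w_{32}=1$. After translations, the triple is inscribed. The change of coordinates multiplies the volume polynomial by a constant. Comparison with (5) therefore gives (8), together with
$$A_2,A_3\le\varepsilon+(1-\varepsilon)A_1\le\varepsilon+A_1.$$

We may assume $m<\frac{17}4$. Then (8) and Lemma 4.2 give $\frac{17}4A_1<T\le4(A_1+\varepsilon)$. Thus $A_1<16\varepsilon$ and $A_2,A_3<17\varepsilon$. The second bound in Lemma 4.2 now yields
$$T-\tfrac{17}4A_1\le C\varepsilon\sqrt{A_1\log(1/\varepsilon)}-\tfrac{17}4A_1\le C^2\varepsilon^2\log(1/\varepsilon).$$
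Since $1-A_1\ge\frac12$, equation (8) proves (2). ∎

### 4.3. Higher dimensions

Put $k=d-3$ and $\beta_j=\binom{k+j}j^{-1}$. Write $g_{\varepsilon,m}=g_0+x_3g_1+x_3^2g_2$ with $g_j\in\mathbb R[x_1,x_2]$, and define
$$G_{\varepsilon,m}=x_3^k\big(g_0+\beta_1x_3g_1+\beta_2x_3^2g_2\big).$$
We use Berwald's inequality [Be]: if $\varphi\ge0$ is concave on a convex body $B\subset\mathbb R^k$ of volume one, then
$$\beta_2^{-1}\int_B\varphi^2\le\Big(\beta_1^{-1}\int_B\varphi\Big)^2.$$

**Lemma 4.4.** *Let $0<\varepsilon<1$. If $g_{\varepsilon,m}\in\mathcal V(3,3)$, then $G_{\varepsilon,m}\in\mathcal V(3,d)$. If $G_{\varepsilon,m}\in\mathcal V(3,d)$, then $g_{\varepsilon,m}+\theta x_3^2(x_1+x_2)\in\mathcal V(3,3)$ for some $\theta\ge0$.*

*Proof.* Assume $k\ge1$. Suppose that $K_1,K_2\subset\mathbb R^3\times\{0\}$, and that $K_3$ projects onto $B\subset\mathbb R^k$ with fibres $F_t$. Fubini's theorem gives
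$$f_K(x)=x_3^k\int_B\operatorname{vol}_3(x_1K_1+x_2K_2+x_3F_t)\,dt. \tag{9}$$

Let $(K_1,K_2,F)$ realize $g_{\varepsilon,m}$. Take a simplex $B$ of volume one and a barycentric coordinate $\varphi$ on it. The fibres $F_t=\varphi(t)F$ form a convex body. Since $\int_B\varphi^j=\beta_j$, formula (9) gives $G_{\varepsilon,m}$.

Conversely, let $K_1,K_2,K_3$ realize $G_{\varepsilon,m}$. By the degree rule, $\dim(K_1+K_2)=3$ and $\dim K_3=d-1$. After translations and a volume-preserving linear map, we are in the setting of (9), with $\operatorname{vol}_kB=1$ and all $F_t$ in one plane.

Let $F$ be the planar body with support function $\beta_1^{-1}\int_Bh_{F_t}\,dt$. By linearity of mixed volumes, the volume polynomial of $(K_1,K_2,F)$ is
$$g_0+x_3g_1+\lambda x_3^2g_2,\qquad \lambda=\frac{\operatorname{area}F}{\beta_2^{-1}\int_B\operatorname{area}F_t\,dt}.$$
By the Brunn–Minkowski inequality, $\varphi(t)=\sqrt{\operatorname{area}F_t}$ is concave, and $\sqrt{\operatorname{area}F}\ge\beta_1^{-1}\int_B\varphi$. Berwald's inequality gives $\lambda\ge1$, as required. ∎

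**End of the proof of Theorem A.** By Proposition 4.3 and Lemma 4.4, the function
$$\psi(\varepsilon)=\tfrac{17}4-\inf\{m:G_{\varepsilon,m}\in\mathcal V(3,d)\}$$
lies between two positive multiples of $\varepsilon^2\log(1/\varepsilon)$ for small $\varepsilon$. If $\mathcal V(3,d)$ were semialgebraic, so would $\psi$ be. But a positive semialgebraic function is asymptotic to $a\varepsilon^r$ as $\varepsilon\downarrow0$, for some $a>0$ and $r\in\mathbb Q$. This is a contradiction. ∎

## 5. Encoding a shear by mixed volumes

Both undecidability proofs use the third dimension to compare a planar body with its image under the shear $\tau(x,y)=(x,y+x)$. This shear preserves $w$ and $\ell$, and translates slope measures by $+1$. We also write $\tau$ for this translation of measures.

A *linear condition* on a tuple of bodies is an affine-linear equation in its mixed volumes, with rational coefficients. The *standard frame* in $\mathbb R^3$ consists of the five segments
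$$E_i=\operatorname{conv}\{0,e_i\}\quad(i=1,2,3),\qquad S_s=\operatorname{conv}\{0,e_1-e_2+se_3\}\quad(s=0,1).$$

**Lemma 5.1.** *Five bodies with the same mixed volumes as the standard frame are carried to it by a volume-preserving linear map and translations.*

*Proof.* Give the five bodies the same names as above. The sum $L=E_1+E_2+E_3$ has volume one. Each of the five bodies $F$ satisfies $[F,F,L]=0$, so it is a segment. Take the direction vectors of the $E_i$ as a basis. The prescribed determinants show that $S_0$ and $S_1$ have direction vectors $(1,\pm1,0)$ and $(1,\pm1,\pm1)$. Their second coordinates agree, because $[S_0,S_1,E_3]=0$. Reflections in the second and third coordinates fix the remaining signs. ∎

Fix the standard frame. The condition $[K,E_1,E_3]=0$ says that a translate of $K$ lies in the *first plane* $\operatorname{span}(e_1,e_3)$. Similarly, $[K,E_2,E_3]=0$ places it in the *second plane* $\operatorname{span}(e_2,e_3)$. Identify both planes with $\mathbb R^2$ using these bases. Then $E_1$ is the horizontal unit segment, with slope measures $\delta_0$.

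The projection along $S_s$ is $\pi_s(x,y,z)=(x+y,z+sy)$, and
$$[K,L,S_s]=[\pi_sK,\pi_sL],\qquad [K,E_3,S_s]=w(\pi_sK). \tag{10}$$
It acts as the identity on the first plane and as $\tau^s$ on the second. This provides two kinds of linear conditions.

**Equality of slope measures.** Fix $s\in\{0,1\}$. Let $X,Y$ be formal rational combinations of bodies in the first plane and bodies $\tau^sB$ with $B$ in the second plane. Write $X\simeq Y$ for the equations
$$w(X-Y)=0,\qquad [X-Y,X-Y]=0.$$
By (10), these are linear conditions. By (3), they hold exactly when $\mu_X^\pm=\mu_Y^\pm$.

**Disjointness.** Let $A,B$ be in the first plane, with copies $\hat A\simeq A$ and $\hat B\simeq B$ in the second. Since $|r-1|+|r+1|-2|r|=2(1-|r|)_+$, formula (2) gives
$$[A,\tau\hat B]+[B,\tau\hat A]-[A,\hat B]-[B,\hat A]=\sum_\pm\iint(1-|s-t|)_+\,d\mu_A^\pm(s)\,d\mu_B^\pm(t).$$
Write $A\perp B$ for the linear condition that the left side vanishes. For slope measures supported on $\mathbb Z$, it says exactly that $\mu_A^\pm$ and $\mu_B^\pm$ have no common atom, for each choice of sign.

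## 6. Proof of Theorem B

### 6.1. Register machines

Consider a finite set of *transitions* $t$. Each has a vector $\Delta_t\in\{-1,0,1\}^p$ and a set $Z_t\subset\{1,\dots,p\}$. An *infinite run* from $a\in\mathbb N^p$ is a sequence $t_0,t_1,\dots$ such that, for all $k\geq0$,
$$a(k):=a+\Delta_{t_0}+\dots+\Delta_{t_k}\in\mathbb N^p,\qquad a(k)_i=0\ \text{ for }i\in Z_{t_k}.$$

There is a fixed system of this kind for which the set of $a$ admitting an infinite run is not recursively enumerable. To obtain one, take a register machine with undecidable halting problem [Mi], in which no instruction is its own successor. Use one coordinate for each register, and one for each instruction to indicate whether it is current. An increment instruction gives one transition, a test-and-decrement instruction gives two, and a halting instruction gives none. The sets $Z_t$ enforce the zero tests. Infinite runs from machine configurations are then exactly the nonhalting computations. Fix this system.

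### 6.2. The linear conditions

Take five frame bodies. In the first plane take bodies $\Omega,\Omega',C_1,\dots,C_p$, and one body $U_t$ for each transition. Give each of these bodies $X$ a copy $\hat X\simeq X$ in the second plane. Take further bodies $W_i^\pm$, $0\le i\le p$, in the first plane. By Section 5, all these requirements are linear conditions. The total number $n_1$ of bodies is fixed.

For $a\in\mathbb N^p$, put
$$D_0=\sum_tU_t-\Omega,\qquad D_i=C_i-\tfrac12\tau\hat C_i-a_iE_1-\sum_t\Delta_{t,i}U_t\quad(1\le i\le p).$$
Impose the further conditions
$$\Omega\simeq E_1+\tfrac12\tau\hat\Omega,\qquad \Omega'\simeq E_1+\tfrac14\tau\hat\Omega', \tag{11}$$
$$W_i^\pm\simeq\tfrac18\Omega'\pm D_i\quad(0\le i\le p), \tag{12}$$
$$U_t\perp U_{t'}\quad(t\ne t'),\qquad U_t\perp C_i\quad(i\in Z_t). \tag{13}$$
Together, the conditions define a rational affine subspace $\mathcal L_a$, computable from $a$. The tolerance in (12) will allow us to make all mixed volumes rational.

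**Lemma 6.1.** *If $\mathcal L_a$ meets $\mathcal V(n_1,3)$, then there is an infinite run from $a$.*

*Proof.* Let $\omega,\omega',\gamma_i,\zeta_t$ be the upper slope measures of $\Omega,\Omega',C_i,U_t$. For $0<q<1$, the operator $I-q\tau$ on finite signed measures has inverse $\sum_{k\ge0}q^k\tau^k$. Hence (11) gives
$$\omega=\sum_{k\ge0}2^{-k}\delta_k,\qquad \omega'=\sum_{k\ge0}4^{-k}\delta_k. \tag{14}$$
By (12), $|\mu_{D_i}^+|\le\omega'/8$ as measures. For $i=0$, this shows that every $\zeta_t$ is supported on $\mathbb N$. Inverting $I-\tau/2$ then shows the same for every $\gamma_i$.

Put $u_t(k)=2^k\zeta_t(\{k\})$ and $c(k)_i=2^k\gamma_i(\{k\})$ for $k\ge0$, and set $c(-1)=a$. Then
$$\Big|\sum_tu_t(k)-1\Big|\le\frac{2^{-k}}8,\qquad \Big\|c(k)-c(k-1)-\sum_tu_t(k)\Delta_t\Big\|_\infty\le\frac{2^{-k}}8.$$
By the first inequality and (13), exactly one transition $t_k$ has $u_{t_k}(k)>0$. Define $a(k)$ from these transitions. Summing the errors gives
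$$\|c(k)-a(k)\|_\infty\le\sum_{j=0}^k\frac{2^{-j}}4<\frac12.$$
We have $c(k)\ge0$, and (13) gives $c(k)_i=0$ for $i\in Z_{t_k}$. The integer vector $a(k)$ therefore has the same two properties. ∎

### 6.3. Making the mixed volumes rational

Let $X$ be a weighted $\ell^1$ space on a countable index set. Call $\mathcal U\subset X$ *finitely open* if its intersection with $z+\mathbb R^F$ is relatively open for every $z\in X$ and every finite set $F$ of indices.

**Lemma 6.2.** *Let $\Phi:X\to\mathbb R^M$ be a continuous polynomial map that sends finitely supported rational vectors into $\mathbb Q^M$. If $\mathcal U$ is nonempty and finitely open, then $\Phi(\mathcal U)$ contains a rational point.*

*Proof.* Let $r$ be the maximal rank of $D\Phi$. If $r=0$, then $\Phi$ is the rational constant $\Phi(0)$. Otherwise, by density, some $r\times r$ minor $J$ of the Jacobian is nonzero at a finitely supported vector $z^*$. Suppose it uses the components $\Phi'=(\Phi_1,\dots,\Phi_r)$ and the set $F$ of variables.

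Take $z^0\in\mathcal U$. For a sufficiently large finite set $G$, the vector equal to $z^*$ on $G$ and to $z^0$ elsewhere is close to $z^*$. Hence $J$ is a nonzero polynomial on $z^0+\mathbb R^G$. By finite openness, $J(z)\ne0$ for some $z\in\mathcal U$.

By the inverse function theorem in Banach spaces, $\Psi(x)=(\Phi'(x),x|_{F^c})$ is a diffeomorphism from a neighbourhood of $z$ onto a product of balls. Since $D\Phi$ has rank at most $r$, the derivative of $\Phi\circ\Psi^{-1}$ along the second factor vanishes. On this neighbourhood, $\Phi$ is therefore determined by $\Phi'$.

Choose finitely supported rational vectors $z_j\to z$. For large $j$, put
$$z_j'=\Psi^{-1}\big(\Phi'(z_j),z|_{F^c}\big).$$
Then $\Phi(z_j')=\Phi(z_j)\in\mathbb Q^M$. Also $z_j'\to z$ within $z+\mathbb R^F$, so $z_j'\in\mathcal U$ for large $j$. ∎

**Lemma 6.3.** *If there is an infinite run from $a$, then $\mathcal L_a\cap\mathcal V(n_1,3)$ contains a rational point.*

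*Proof.* The run defines measures
$$\gamma_i^0=\sum_k2^{-k}a(k)_i\,\delta_k,\qquad \zeta_t^0=\sum_{k:\,t_k=t}2^{-k}\delta_k.$$
Let $X$ consist of the tuples $z=(\gamma_i,\zeta_t)$ of signed measures, each supported on the support of the corresponding measure above, for which the norm
$$\sum_k(1+k)\Big(\sum_i|\gamma_i(\{k\})|+\sum_t|\zeta_t(\{k\})|\Big)$$
is finite. Since $a(k)=O(1+k)$, the run gives an element $z^0\in X$.

For $z\in X$, assign $\gamma_i,\zeta_t$ to $C_i,U_t$, and assign the measures (14) to $\Omega,\Omega'$. Assign the same measures to the copies. Assign to $W_i^\pm$ the signed measures prescribed by (12).

Let $\mathcal U$ be the set of $z$ for which all coordinates are positive and the measure of each $W_i^\pm$ is positive at every $k\in\mathbb N$. At $z^0$ the measures of all the $D_i$ vanish, so $z^0\in\mathcal U$. Each coordinate occurs in only finitely many of these strict inequalities. Thus $\mathcal U$ is finitely open.

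A positive measure $\rho$ on $\mathbb N$ with finite first moment is both slope measures of the convex body
$$\sum_k\rho(\{k\})\operatorname{conv}\{0,(1,k)\}.$$
So each $z\in\mathcal U$ gives a tuple of bodies which, together with the standard frame, satisfies all the conditions. Condition (13) follows from the choice of supports.

Each mixed volume of this tuple is a sum, over triples of segments, of the product of their weights and their absolute determinant. The determinant is bounded by the product of the lengths. The same series therefore defines a continuous polynomial map $\Phi$ on all of $X$.

Suppose $z$ is finitely supported and rational. Each assigned measure is then a finite rational combination of point masses, $\omega$ and $\omega'$. The direction vectors are $(1,0,k)$, $(0,1,k)$, $e_3$ and $(1,-1,s)$. Each absolute determinant is either an integer constant or has the form $|k-l-s|$, where $k,l$ are two of the indices and $s\in\{0,1\}$. Splitting the sums according to the sign of $k-l-s$ reduces them to geometric series with rational ratios and their derivatives. Hence $\Phi(z)$ is rational, and Lemma 6.2 applies. ∎

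**Proof of Theorem B.** By Lemmas 6.1 and 6.3, there is an infinite run from $a$ exactly when some rational point of $\mathcal V(n_1,3)$ lies in $\mathcal L_a$. So the rational points of $\mathcal V(n_1,3)$ are not recursively enumerable. As this set is a cone, membership is undecidable for integer points as well.

For $d>3$ and a nonzero cubic $f$, we claim that
$$f\in\mathcal V(n_1,3)\iff x_{n_1+1}^{d-3}f\in\mathcal V(n_1+1,d).$$
For the forward implication, add a unit cube in a complementary subspace. For the converse, the degree rule shows that the first $n_1$ bodies and the last body lie, after translations, in complementary subspaces of dimensions $3$ and $d-3$. The volume then factors.

Finally, adding unused variables does not affect realizability. Thus $n_0=n_1+1$ works. ∎

## 7. Proof of Theorem C

We use Matiyasevich's nine unknowns theorem [Jo]: it is undecidable whether a polynomial $q\in\mathbb Z[y_1,\dots,y_9]$ has a zero in $\mathbb N^9$. The strategy of combining Hilbert's tenth problem with a penalty term comes from the work of Hatami and Norine on graph densities [HN].

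In $\mathbb R^3$, take the five frame bodies. For $1\le j\le9$, take $A_j,P_j$ in the first plane and $B_j$ in the second. Besides the frame and plane conditions, impose
$$w(P_j)=1,\qquad [P_j,P_j]=0,\qquad A_j\simeq B_j,\qquad \tau B_j+E_1\simeq A_j+P_j. \tag{15}$$
These are linear conditions on $32$ bodies. Put $y_j=[E_1,P_j,S_0]$.

In $\mathbb R^d$, add a 33rd body $M$. In the conditions and in the definition of $y_j$, read every triple bracket $[K,K',K'']$ as
$$[K,K',K'',M[d-3]]/(d-3)!. \tag{16}$$
Also require every mixed volume containing $M$ at least $d-2$ times to vanish. Call the resulting finite list of linear conditions $\mathcal L$.

Every $y\in\mathbb N^9$ comes from a tuple satisfying $\mathcal L$. Indeed, take $M$ to be a unit cube complementary to $\mathbb R^3$ (a point if $d=3$), and take
$$A_j=B_j=\sum_{k=0}^{y_j-1}\operatorname{conv}\{0,(1,k)\},\qquad P_j=\operatorname{conv}\{0,(1,y_j)\}.$$
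We need a quantitative converse.

**Proposition 7.1.** *There are $c,C>0$, depending only on $d$, with the following property. Suppose all mixed volumes of $33$ bodies are at most $R$, where $R\ge2$. Suppose every equation of $\mathcal L$ holds with error at most $\delta\in(0,1]$. Then $\operatorname{dist}(y_j,\mathbb N)\le R^C\delta^c$ for all $j$.*

*Proof.* Call a quantity *bounded* if its absolute value is at most $R^C$, and *small* if its absolute value is at most $R^C\delta^c$. The constants depend only on $d$ and may change finitely many times. We may assume $\delta\le R^{-C_0}$ for a large constant $C_0$, since otherwise the conclusion is trivial. Small Hausdorff perturbations of bodies of bounded diameter change their mixed volumes by small amounts.

We use the following observation. If $K$ is not within distance $\eta$ of any $(j-1)$-flat, choosing points successively gives a $j$-simplex in $K$ of volume at least $\eta^j/j!$. If $L$ contains a ball of radius $r$, monotonicity then gives
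$$[K[j],L[d-j]]\ge c\,\eta^jr^{d-j}. \tag{17}$$

*Step 1: reduction to $\mathbb R^3$.* The sum $L$ of all the bodies has bounded volume. Its volume is at least the quantity (16) for $E_1,E_2,E_3$, and hence at least $\frac12$. After normalization, all bodies have bounded diameter, and $L$ contains a ball of radius $c$.

The number $[M[d-2],L,L]$ is small. By (17), a small perturbation replaces $M$ by a body $M'$ in a $(d-3)$-flat. By the projection formula, the numbers (16) now equal $\operatorname{vol}_{d-3}(M')$ times the brackets of the projections along this flat. After rescaling, they are the brackets of $32$ bodies in $\mathbb R^3$. These brackets are bounded and satisfy the conditions up to small errors.

*Step 2: making the frame exact.* Normalize again, so that all diameters are bounded. The sum $E_1+E_2+E_3$ has volume at least $\frac12$ and bounded diameter, so it contains a ball of radius $R^{-C}$. By (17) with $j=2$, a small perturbation makes all five frame bodies segments.

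The direction vectors of $E_1,E_2,E_3$ are bounded, and their absolute determinant differs from $1$ by a small amount. The linear map sending them to the standard basis is therefore bounded, and it changes all mixed volumes by small amounts. The determinant argument of Lemma 5.1 shows that, after reflections, $S_0,S_1$ are within small distance of the standard segments. Replace them by those segments.

Each remaining body now has small width normal to its prescribed plane. After translation, replace it by its projection to that plane.

*Step 3: integrality.* Fix $j$ and omit it from the notation. The body $P$ has small area, and $w(P)-1$ is small. Thus $P$ is within small distance of a chord joining a leftmost point to a rightmost point. We may replace $P$ by $\operatorname{conv}\{0,(1,p)\}$, where $|p|-y$ is small. Adding a small horizontal segment to $A$ or $B$, we may also assume $w(A)=w(B)$.

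Both $A-B$ and $\tau B+E_1-A-P$ now have width zero. Put $\mu=\mu_A^+$ and
$$\sigma=\tau\mu+\delta_0-\mu-\delta_p.$$
By (3), (15) and the triangle inequality, the distribution function of $\sigma$ has $L^2$ norm at most $\eta$, for some small $\eta\in(0,1]$.

Let $\varphi(t)=e^{2\pi it}(1-\eta|t|)_+$. Then $\|\varphi'\|_2\le(2\pi+1)\sqrt{2/\eta}$. Integration by parts gives $|\int\varphi\,d\sigma|\le11\sqrt\eta$. We also have $|\varphi(t+1)-\varphi(t)|\le\eta$ and $|\varphi(p)-e^{2\pi ip}|\le\eta|p|$. Therefore
$$4\operatorname{dist}(p,\mathbb Z)\le|1-e^{2\pi ip}|\le11\sqrt\eta+\eta\big(w(A)+|p|\big).$$
The right side is small, and hence so is $\operatorname{dist}(y,\mathbb N)$. ∎

In particular, $\mathbb N^9$ is a linear image of an affine section of $\mathcal V(33,d)$. So $\mathcal V(33,d)$ is not definable in any o-minimal expansion of the real field.

**Proof of Theorem C.** It suffices to treat $n=33$. Fix rational constants $c,C$ for which Proposition 7.1 holds. Let $v$ be the vector of all mixed volumes. Put $R(v)=2+|v|^2$, and let $\mathcal E(v)$ be the sum of the squared errors in $\mathcal L$.

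Given $q$, compute an integer $N_q$ such that
$$|q(y)-q(y')|\le R^{N_q}\|y-y'\|_\infty$$
whenever $R\ge2$ and $\|y\|_\infty,\|y'\|_\infty\le R+1$. Choose an integer $N$ with $cN/2\ge C+N_q+2$, and define
$$H_q(v)=R(v)^N\mathcal E(v)+2q(y(v))^2-1.$$

If $q$ has a zero in $\mathbb N^9$, the tuple constructed before Proposition 7.1 gives $H_q=-1$.

Conversely, suppose $H_q(v)<0$ at a point $v\in\mathcal V(33,d)$, and write $R=R(v)$. Then $\mathcal E(v)<R^{-N}$ and $|q(y)|<1/\sqrt2$. Proposition 7.1, with $\delta=R^{-N/2}$, gives $y'\in\mathbb N^9$ with $\|y-y'\|_\infty\le R^{-N_q-2}$. Hence $|q(y')|<1/\sqrt2+1/4<1$, so $q(y')=0$.

Thus $H_q\ge0$ on $\mathcal V(33,d)$ exactly when $q$ has no zero in $\mathbb N^9$.

It remains to homogenize. Let $v_*$ be the quantity (16) for $E_1,E_2,E_3$, and put
$$\widetilde H_q(v)=v_*^{\deg H_q}H_q(v/v_*).$$
The set $\mathcal V(33,d)$ is a cone in which the points with $v_*>0$ are dense. So if $H_q\ge0$ on this set, then $\widetilde H_q\ge0$ on it too. If $q$ has a zero, the tuple above has $v_*=1$ and $\widetilde H_q=-1$. Clearing denominators completes the reduction. ∎

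## 8. Proof of Theorem D

We use Gurvits's analogue of the van der Waerden inequality [Gu, Theorem 2.1]. In our normalization it states that
$$V(K_1,\dots,K_d)\ge d^{-d}\inf_{t_1,\dots,t_d>0}\frac{f_K(t)}{t_1\cdots t_d}. \tag{18}$$
When the mixed volume is positive, equality holds only if the bodies are homothetic.

Put $S=\operatorname{vol}(K_1+\dots+K_\ell)^{1/d}$. By the Brunn–Minkowski inequality, $S\ge\ell$. Given positive $t_1,\dots,t_d$, choose $j\le\ell$ with $t_j=\min_{i\le\ell}t_i$. Then
$$\sum_it_iK_i=t_j(K_1+\dots+K_\ell)+\sum_{i\le\ell}(t_i-t_j)K_i+\sum_{i>\ell}t_iK_i.$$
The Brunn–Minkowski and arithmetic–geometric mean inequalities give
$$f_K(t)^{1/d}\ge(S-\ell+1)t_j+\sum_{i\ne j}t_i\ge d\big((S-\ell+1)\,t_1\cdots t_d\big)^{1/d}.$$
By (18), $m\ge S-\ell+1$. This is the claimed bound.

Equality forces equality in (18). Hence, up to translations, $K_i=r_iK$ with $\operatorname{vol}K=1$ and $r_i\ge1$. For such bodies, equality means
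$$\prod_{i=1}^dr_i=1+\sum_{i\le\ell}(r_i-1).$$
Expanding the product in the numbers $r_i-1\ge0$ shows that this holds exactly when at most one $r_i$ exceeds $1$, and its index is at most $\ell$. ∎

## References

[ABS] G. Averkov, C. Borger, I. Soprunov, *Inequalities between mixed volumes of convex bodies: volume bounds for the Minkowski sum*, arXiv:2002.03065.

[AS] G. Averkov, I. Soprunov, *Plücker-type inequalities for mixed areas and intersection numbers of curve arrangements*, arXiv:2112.13128.

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[Be] L. Berwald, *Verallgemeinerung eines Mittelwertsatzes von J. Favard für positive konkave Funktionen*, Acta Math. 79 (1947).

[BH] P. Brändén, J. Huh, *Lorentzian polynomials*, Ann. of Math. 192 (2020).

[CP] S. H. Chan, I. Pak, *Equality cases of the Alexandrov–Fenchel inequality are not in the polynomial hierarchy*, Forum Math. Pi 12 (2024).

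[GS] D. Gerrity, I. Soprunov, *On the discrete Heine–Shephard problem for four lattice polygons*, arXiv:2602.16104.

[Gu] L. Gurvits, *A polynomial time algorithm to approximate the mixed volume within a simply exponential factor*, arXiv:cs/0702013.

[He] R. Heine, *Der Wertvorrat der gemischten Inhalte von zwei, drei und vier ebenen Eibereichen*, Math. Ann. 115 (1938).

[HMWX] J. Huh, M. Michałek, B. Wang, J. Xiao, *Correlation inequalities for volume polynomials*, arXiv:2610.34562.

[HN] H. Hatami, S. Norine, *Undecidability of linear inequalities in graph homomorphism densities*, J. Amer. Math. Soc. 24 (2011).

[Hu] J. Huh, *Volume polynomials*, arXiv:2601.13249.

[Jo] J. P. Jones, *Universal Diophantine equation*, J. Symbolic Logic 47 (1982).

[Mi] M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967.

[Sc] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.

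[Sh] G. C. Shephard, *Inequalities between mixed volumes of convex sets*, Mathematika 7 (1960).
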